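\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\vep}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bb}{\mathbf b}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sd}{\mathsf d}
\newcommand{\EN}{\mathcal E_N}
\newcommand{\GN}{C_{\mathsf{GN}}}
\newcommand{\EM}{\gamma_{\mathsf{EM}}}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\cc}{^\circ}
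\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{\bf The critical 2D delta-Bose gas up to the collision set:\\ uniform convergence with optimal rate and growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Feynman--Kac semigroups that approximate the 2D delta-Bose gas of $N$ particles in the critical window are known to converge pointwise when the particles start apart. The main result shows that, after division by an explicit product of logarithms, they converge uniformly over all initial conditions, multiple collisions included, and over all test functions bounded by one. The rate is $1/\log\vep^{-1}$, and we compute its coefficient at every initial condition. The error bound holds for all times, with any exponential growth rate above the $N$-particle binding energy. We prove that the logarithm of this energy is $4\pi\GN N+O(N^{2/3})$, where $\GN$ is the sharp Gagliardo--Nirenberg constant. This confirms the leading order of the predictions of Rajeev and of Hammer and Son. The method is a ground-state transform by a product of two-particle scattering solutions. As an application, we obtain exact asymptotics for all the integer one-point moments of the mollified stochastic heat equation.

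\medskip
\noindent\emph{Keywords}: Delta-Bose gas; Schr\"odinger semigroups; ground-state transform; heat kernel bounds; binding energy; stochastic heat equation.

\smallskip
\noindent\emph{Mathematics Subject Classification (2020)}: 60J55, 60H15, 35K08, 81V70
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
This paper concerns $N\ge2$ planar particles with the formal Hamiltonian
\[
-\frac12\sum_{i=1}^N\Delta_{x^i}-\Lambda\sum_{i<j}\delta(x^j-x^i).
\]
Its semigroup is constructed from short-range potentials, and it gives the $N$-th moments of the critical two-dimensional stochastic heat flow. Our aim is to determine the error of this construction for all initial conditions and all times.

We first describe the approximations. For $x=(x^1,\dots,x^N)\in\R^{2N}$ and a pair $\bi=(i,j)$ with $i<j$, write $x^\bi=x^j-x^i$. The \emph{collision set} $\Sigma$ consists of those $x$ with $x^\bi=0$ for some $\bi$. Take a Borel function $\phi:\R^2\to\R$ and $\lambda\in\R$ such that, for some $M<\infty$ and $\delta\in(0,1]$,
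\begin{equation}\label{ass}
\int\phi=1,\qquad |\phi(z)|\le M(1+|z|)^{-2-\delta},\qquad |\lambda|\le M.
\end{equation}
With $L=\log\vep^{-1}$ and a standard Brownian motion $B$ in $\R^{2N}$, set
\begin{gather}
\Lambda_\vep=\frac{2\pi}{L}+\frac{2\pi\lambda}{L^2},\qquad V(z)=\Lambda_\vep\vep^{-2}\phi(z/\vep),\qquad \mathbf V(x)=\sum_\bi V(x^\bi),\notag\\
P_{\vep;t}f(x)=\E_x\Big[\exp\Big\{\int_0^t\mathbf V(B_s)\dd s\Big\}f(B_t)\Big],\qquad f\in\mathscr B_b(\R^{2N}).\label{def:P}
\end{gather}
The limit is parametrized by a constant $\beta>0$. With Euler's constant $\EM$, put
\begin{gather*}
\Phi(z)=-\int\log|z-y|\,\phi(y)\dd y,\qquad \mathsf m=\int\Phi\phi,\qquad \mathsf v=\int(\Phi-\mathsf m)^2\phi,\\
\tfrac12\log\beta=\mathsf m+\log2+\lambda-\EM .
\end{gather*}

The limiting semigroup $P^\beta_t$ was first constructed on $L_2$; see \cite{AGHH} for two particles and \cite{DFT,DR} for many. Gu, Quastel and Tsai \cite{GQT} proved the $L_2$-convergence of \eqref{def:P}, which was extended to more general potentials in \cite{GH} and to weighted spaces in \cite{ST}. The closest earlier result is due to Chen \cite{Chen21,Chen24}: if $\phi$ is a continuous probability density with compact support, then
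\begin{equation}\label{chen}
P_{\vep;t}f(x)\to P^\beta_tf(x),\qquad t\ge0,\ f\in\mathscr B_b(\R^{2N}),\ x\notin\Sigma.
\end{equation}
The main theorem of \cite{Chen21} is the case $N=2$, in the relative coordinate. No rate is given in \eqref{chen}. The excluded set $\Sigma$, where the semigroups diverge, contains the initial conditions that give the one-point moments of the stochastic heat equation.

The divergence is captured by the following normalization:
\[
\ell(r)=\max\{1,\log r^{-1}\},\qquad \Pi_r(x)=\prod_\bi\ell(|x^\bi|\vee r),\quad r\ge0.
\]
Let $n_2(x)$ and $n_3(x)$ count the unordered pairs and triples of particles that occupy the same position in $x$. By Brownian scaling, the bottom of the spectrum of the limiting Hamiltonian has the form $-\beta\EN$, so that $\|P^\beta_t\|_{L_2\to L_2}=\e^{\beta\EN t}$. Here $\EN\ge\mathcal E_2=1$.

\begin{thm}[Main result]\label{thm:main}
Let $N\ge2$, assume \eqref{ass}, and let $f\in\mathscr B_b(\R^{2N})$.

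\noindent{\rm(1$\cc$)} For $t>0$, the function $P_t^\beta f/\Pi_0$ extends to a bounded continuous function $\fP^\beta_tf$ on $\R^{2N}$. Its values are entire functions of $\log\beta$, and $\fP_t^\beta\1>0$ everywhere.

\noindent{\rm(2$\cc$)} Set $\fP_0^\beta f=f/\Pi_0$. For every $q>\beta\EN$, there are $C,\vep_0>0$, independent of $f$, such that
\begin{equation}\label{main:rate}
\sup_{x\in\R^{2N}}\bigg|\frac{P_{\vep;t}f(x)}{\Pi_\vep(x)}-\fP^\beta_tf(x)\bigg|\le\frac{C\e^{qt}\|f\|_\infty}{\log\vep^{-1}},\qquad\forall\;t\ge0,\ \vep\le\vep_0.
\end{equation}

\noindent{\rm(3$\cc$)} For all $t>0$ and $x\in\R^{2N}$,
\begin{equation}\label{main:first}
\begin{split}
&\lim_{\vep\to0}\,\log\vep^{-1}\bigg(\frac{P_{\vep;t}f(x)}{\Pi_\vep(x)}-\fP^\beta_tf(x)\bigg)\\
&\quad=\Big[2(\mathsf v-\lambda^2)\beta\partial_\beta+\big(\Phi(0)-\mathsf m-\lambda\big)n_2(x)-3\log\tfrac43\cdot n_3(x)\Big]\fP^\beta_tf(x).
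\end{split}
\end{equation}
\end{thm}

By \eqref{main:first}, the rate in \eqref{main:rate} is optimal for every $(\phi,\lambda)$ when $N\ge3$. If $\mathsf v\ne\lambda^2$, it is optimal for all $N\ge2$, and no $q<\beta\EN$ is possible (Remark~\ref{rmk:opt}). Theorem~\ref{thm:kernel} adds two-sided bounds and convergence for the kernels, and an expansion to all orders in $1/L$ off $\Sigma$.

It is then natural to ask how the growth rate in \eqref{main:rate} depends on $N$. Let $\GN$ be the best constant in the inequality $\|u\|_4^4\le\GN\|u\|_2^2\|\nabla u\|_2^2$ on $H^1(\R^2)$. The mean-field arguments of Rajeev \cite{Rajeev} and of Hammer and Son \cite{HS} predict that $\EN^{1/N}\to\e^{4\pi\GN}\approx8.567$. The best rigorous bounds we know are $cN\le\log\EN\le CN\log N$, obtained by Li and Wang \cite{LW}; the lower bound builds on Ganguly and Nam \cite{GN}. Our second result proves the prediction.

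\begin{thm}\label{thm:energy}
There is an absolute constant $C$ such that, for all $N\ge2$,
\[
-C\log N\le\log\EN-4\pi\GN N\le CN^{2/3}.
\]
\end{thm}

We do not claim that these error terms are optimal, and we do not track the dependence on $N$ of the prefactor $C$ in \eqref{main:rate}.

The proofs use no diagram expansions. We conjugate \eqref{def:P} by a product of two-particle zero-energy solutions, a device that goes back to Jastrow \cite{Jastrow} and Dyson \cite{Dyson}. Related transforms by Macdonald functions appear in Chen's constructions of diffusions for the limiting model \cite{Chen22,Chen25}. The conjugation replaces the singular potential by a Muckenhoupt weight and a three-body potential. The latter has size $(r\log r)^{-2}$ at distance $r$ from a triple collision, and so is integrable along the weighted diffusion. The part of this integral below the scale $\vep$ produces the constant $\log\frac43$ in \eqref{main:first}. For three particles, the cubic logarithm in $\Pi_0$ agrees with the wave-function asymptotics derived by Kartavtsev and Malykh \cite{KM}. For Theorem~\ref{thm:energy}, we apply the same conjugation at the smallest scale on which many particles cluster.

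As an application, let $\phi$ be a covariance function. Let $Z_\vep$ solve the It\^o equation $\partial_tZ_\vep=\frac12\Delta Z_\vep+\Lambda_\vep^{1/2}Z_\vep\xi_\vep$ with $Z_\vep(0,\cdot)=1$, where $\xi_\vep$ is white in time with spatial covariance $\vep^{-2}\phi(\cdot/\vep)$. Let $\mathscr Z_t$ be the critical stochastic heat flow \cite{CSZ,Tsai} with flat initial condition, normalized so that its $N$-th moment measure has density $P_t^\beta\1$.

\begin{cor}\label{cor:mom}
For $N\ge2$ and $t>0$, set $c_N=\fP^\beta_t\1(0)\in(0,\infty)$. Then
\[
\E\big[Z_\vep(t,z)^N\big]=\big(c_N+O(1/L)\big)L^{\binom N2},\qquad
\E\bigg[\Big(\frac{\mathscr Z_t(\{|z|\le r\})}{\pi r^2}\Big)^N\bigg]\underset{r\to0}{\sim}c_N(\log r^{-1})^{\binom N2}.
\]
\end{cor}

For the second moment sequence, Liu and Zygouras \cite{LZ} found the exponent $\binom N2+o(1)$. Liu and Xie \cite{LX} then proved matching bounds up to constant factors, for all real orders. For integer orders, the corollary shows that the normalized moments converge.

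\medskip
\noindent\textbf{Frequently used notation.} The constants $C,c\in(0,\infty)$ may vary between occurrences, and $A\asymp A'$ means $cA\le A'\le CA$. We write $P_t$ for the semigroup of $B$ and
\[
\Gamma_t(x,y)=t^{-N}\e^{-c|x-y|^2/t},\qquad \tG_t(x,y)=\frac{\Gamma_t(x,y)}{\Pi_{\sqrt t}(x)\Pi_{\sqrt t}(y)},\qquad \Xi_t=\Big(\frac{\Pi_0}{\Pi_{\sqrt t}}\Big)^2.
\]
The constant $c$ in $\Gamma_t$ also varies, in particular between the two sides of $\asymp$. The two smallest entries of the family $(|x^\bi|\wedge1)_\bi$ are $\rho_1(x)\le\rho_2(x)$, with $\rho_2=1$ if $N=2$. Finally, $E_\vep$ is the supremum of the $L_2$-spectrum of $\frac12\Delta+\mathbf V$.

\section{Attractive interactions as a change of weight}\label{sec:weight}
This section proves Theorem~\ref{thm:main}. We call $(\phi,\lambda,\vep)$ \emph{admissible} if \eqref{ass} holds and $\vep$ is below a small threshold depending on $M$, $\delta$ and $\kappa$. Here $\kappa\in(0,\delta)$ is fixed, as are $\theta=(1-\kappa)/2$ and $T\ge2$. Constants depend only on $N,M,\delta,\kappa,T$, and we enlarge $M$ when needed. Two Gaussian estimates are deferred to Section~\ref{sec:gauss}.

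We start with some elementary facts. For $0<r\le R$,
\begin{equation}\label{ell}
\ell(R)\le\ell(r)\le\ell(R)\big(1+\log(R/r)\big),\qquad r\ell(r)\le R\ell(R).
\end{equation}
Hence $D(r)=1\wedge(\vep/r)^\kappa$ satisfies
\begin{equation}\label{D}
\frac{D(r)}{\ell(r)}\le\frac CL,\qquad\int_0^{\vep^2}\frac{\dd s}{s\ell(\sqrt s)^2}=\frac2L,\qquad\int_{\vep^2}^T\frac{D(\sqrt s)\dd s}{s\ell(\sqrt s)^2}\le\frac C{L^2}.
\end{equation}
Also, for $s\le t\le r^2$, with smaller constants $c$ on the right-hand sides,
\begin{equation}\label{shift}
\Gamma_t(x,y)\Pi_r(x)\le C\Gamma_t(x,y)\Pi_r(y),\qquad\Gamma_s(x,z)\Gamma_t(z,y)\le C\Gamma_s(x,z)\Gamma_t(x,y).
\end{equation}

\subsection{The two-particle scattering solution}

\begin{lem}\label{lem:scatter}
For every admissible triple, there are $a_\vep>0$ and $u\in C^1(\R^2)$ such that $\Delta u+Vu=0$, $|\nabla u|\le C/\vep$, and
\begin{equation}\label{u}
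\Big|u(z)-\log\frac{a_\vep}{|z|\vee\vep}\Big|+|z|\Big|\nabla u(z)+\frac z{|z|^2}\Big|\le CD(|z|).
\end{equation}
Set $\beta_\vep=4\e^{-2\EM}a_\vep^{-2}$. Then $\log\beta_\vep$ is a convergent power series in $1/L$, and
\begin{equation}\label{betaeps}
\log\frac{\beta_\vep}{\beta}=\frac{2(\mathsf v-\lambda^2)}L+O(L^{-2}),\qquad u(0)=L+\Phi(0)-\mathsf m-\lambda+O(L^{-1}).
\end{equation}
\end{lem}
\begin{proof}
Write $g=\Lambda_\vep/2\pi$, $\langle v\rangle=\int\phi v$, and
\[
\mathcal Gv(z)=-\int\log|z-y|\,\phi(y)v(y)\dd y,\qquad\mathcal G_0v=\mathcal Gv-\langle\mathcal Gv\rangle.
\]
By \eqref{ass}, both operators are bounded for the norm $\sup_z|v(z)|/\log(\e+|z|)$. For small $g$, the equation $v=1+g\mathcal G_0v$ therefore has the unique solution $v=\sum_{n\ge0}g^n\mathcal G_0^n1$, and $\langle v\rangle=1$. Define
\[
u(z)=g^{-1}v(z/\vep),\qquad\log a_\vep=g^{-1}-L-\langle\mathcal Gv\rangle,
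\]
so that $u(z)=\log a_\vep+L+\mathcal Gv(z/\vep)$. Since $\Delta\mathcal Gv=-2\pi\phi v$, we have $\Delta u+Vu=0$. The series for $\log\beta_\vep$ and the expansions \eqref{betaeps} follow from $g^{-1}-L=-\lambda/(1+\lambda/L)$, $\langle\mathcal G1\rangle=\mathsf m$ and $\langle\mathcal G\mathcal G_01\rangle=\mathsf v$.

The function $\mu=\phi v$ has integral one, and $|\mu(y)|\le C(1+|y|)^{-2-\delta}\log(\e+|y|)$. Thus $\mathcal Gv$ and its gradient are bounded on the unit disc. For $|z|\ge1$, in complex notation,
\[
\big|\mathcal Gv(z)+\log|z|\big|+|z|\Big|\nabla\mathcal Gv(z)+\frac z{|z|^2}\Big|\le\int\Big(\big|\log|1-y/z|\big|+\frac{|y/z|}{|1-y/z|}\Big)|\mu(y)|\dd y.
\]
On $|y|\le|z|/2$, the bracket is at most $C|y/z|^\kappa$. On the complement, use $|\mu(y)|\le C|y|^{-2-\kappa}$ and substitute $y=zy'$. Both parts are $O(|z|^{-\kappa})$, and the bounds on $u$ follow by rescaling.
\end{proof}

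Fix a smooth nondecreasing function $F$ with $F(s)=1$ for $s\le0$ and $F(s)=s$ for $s\ge2$. Put
\[
h=F(u),\qquad b=\nabla\log h,\qquad w=\frac{\Delta h}h+V=\frac{F''(u)|\nabla u|^2+V\,(F(u)-uF'(u))}{F(u)}.
\]
For $a>0$, define $h^a,b^a,w^a$ on $\R^2\setminus\{0\}$ in the same way, with $\log(a/|z|)$ in place of $u$ and with $V=0$. The quotient $h^a(z)/\ell(|z|)$ is continuous and positive on $\R^2$ once it is given the value $1$ at the origin.

\begin{lem}\label{lem:h}
Let $|\log a|\le C$ and $\sd=|\log(a_\vep/a)|$. Then, with $r=|z|$:

\noindent{\rm(1$\cc$)} $1\le h\asymp\ell(r\vee\vep)$, $\;|b|\le C/[(r\vee\vep)\ell(r\vee\vep)]$, and $|w|\le C$.

\noindent{\rm(2$\cc$)} $|h-h^a|\le C[(\vep/r)^\kappa+\sd]$, $\;|b-b^a|\le C[D(r)+\sd]/[r\ell(r)]$, and $|w-w^a|\le C(\vep^\kappa+\sd)$.

\noindent{\rm(3$\cc$)} $|h/\ell(r\vee\vep)-h^a/\ell(r)|\le C(1/L+\sd)$.
\end{lem}
\begin{proof}
We have $F(s)\asymp1\vee s$, and both $F'/F$ and its derivative are bounded by $C/F$. Together with \eqref{u}, this gives the bounds on $h$ and $b$ in (1$\cc$), and those in (2$\cc$) for $r\ge\vep$. For $r\le\vep$, use $|u-\log(a_\vep/r)|\le C+\log(\vep/r)$ and $|b|+|b^a|\le C/[r\ell(r)]$.

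On a disc $\{r\le c\}$, both $u$ and $\log(a/r)$ exceed $2$, so $w=w^a=0$. Outside this disc, $|V|\le C\vep^\delta$, and $u-\log(a/r)$ and its gradient are $O(\vep^\kappa+\sd)$. Since $F(s)-sF'(s)$ is bounded, the bounds on $w$ follow. For $r\ge\vep$, (3$\cc$) follows from (2$\cc$) and \eqref{D}. For $r\le\vep$, both quotients are $1+O(1/L)$.
\end{proof}

\subsection{The ground-state transform}
Set $\Psi(x)=\prod_\bi h(x^\bi)$, $m=\Psi^2$ and $\bb=\nabla\log\Psi$. For fixed $\vep$, the functions $\Psi^{\pm1}$, $\nabla\Psi$ and $\Delta\Psi$ are bounded. Hence, on $H^2(\R^{2N})$,
\begin{equation}\label{conj}
\Psi^{-1}\big(\tfrac12\Delta+\mathbf V\big)\Psi=\tfrac12\Delta+\bb\cdot\nabla+W,
\end{equation}
where
\begin{equation}\label{def:W}
W(x)=\sum_\bi w(x^\bi)+\sum_{\{\bi,\bj\}:\,\bi\ne\bj}\nabla_x\log h(x^\bi)\cdot\nabla_x\log h(x^\bj).
\end{equation}
A term of the second sum vanishes unless $\bi$ and $\bj$ share a particle, and then it equals $\pm b(x^\bi)\cdot b(x^\bj)$. The point is that the non-integrable squares $|b(x^\bi)|^2$ do not occur. By Lemma~\ref{lem:h},
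\begin{equation}\label{bW}
|\bb|+\rho_2\ell(\rho_2)|W|\le\frac C{\rho_1\ell(\rho_1)},\qquad|\bb|^2+|W|\le\frac C{(\vep L)^2}.
\end{equation}
We define $\Psi^a$ and $W^a$ from $h^a$ and $w^a$ by the same formulas.

The semigroup $Q_t=\Psi^{-1}P_{\vep;t}\Psi$ is generated by \eqref{conj}. Its kernel with respect to $m(y)\dd y$ is
\[
k_t(x,y)=\frac{P_{\vep;t}(x,y)}{\Psi(x)\Psi(y)},
\]
where $P_{\vep;t}(x,y)$ is the Lebesgue kernel of $P_{\vep;t}$. Since $\mathbf V$ is bounded, $k_t$ is symmetric and jointly continuous in $(t,x,y)$ for $t>0$ \cite{Simon}.

\subsection{A-priori bounds}

\begin{prop}\label{prop:gauss}
For $0<t\le T$ and all $x,y$,
\begin{equation}\label{gauss}
k_t(x,y)\asymp\frac{\Gamma_t(x,y)}{\Pi_{\vep\vee\sqrt t}(x)\Pi_{\vep\vee\sqrt t}(y)},\qquad k_t(x,y)m(y)\le C\Gamma_t(x,y)\Xi_t(y).
\end{equation}
For all $t\ge0$, $\|Q_t\1\|_\infty\le C(1+t)^{2N}\e^{(E_\vep\vee0)t}$.
\end{prop}
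\begin{proof}
For $\gamma\in\R$, let $Q^{(\gamma)}_t$ and $k^{(\gamma)}_t$ be the semigroup and the kernel obtained by replacing $W$ with $\gamma W$ in \eqref{conj}. They correspond to the bounded potential $\mathbf V+(\gamma-1)W$. By the Feynman--Kac formula for Brownian bridges and H\"older's inequality, $\gamma\mapsto k_t^{(\gamma)}(x,y)$ is log-convex.

\step1 We have $m\asymp\Pi_\vep^2$. For $z$ in the ball $\mathsf B(x,r)$, \eqref{ell} gives $\Pi_{\vep\vee r}(z)\asymp\Pi_{\vep\vee r}(x)$ and
\[
1\le\frac{\Pi_\vep(z)}{\Pi_{\vep\vee r}(z)}\le\frac{\Pi_0(z)}{\Pi_r(z)}\le\prod_\bi\Big(1+\log^+\frac r{|z^\bi|}\Big).
\]
The square of the last product has bounded averages over balls of radius $r$. So the average and the infimum of $m$ over $\mathsf B(x,r)$ are both comparable to $\Pi_{\vep\vee r}(x)^2$. Theorem~\ref{thm:cited} now gives the first estimate in \eqref{gauss} for $k^{(0)}_t$ and all $t>0$. For either kernel, the first estimate implies the second, by \eqref{shift} and the last display.

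\step2 By Step 1, \eqref{bW} and Lemma~\ref{lem:avg}, $\|Q_s^{(0)}|W|\|_\infty\le C/[s\ell(\sqrt s)^2]$ for $s\le T$. This bound is integrable, so we can choose $t_0>0$, uniformly over admissible triples, with $\int_0^{t_0}\|Q_s^{(0)}|W|\|_\infty\dd s\le1/8$. For $|\gamma|\le4$ and $t\le t_0$, the $n$-th term of the perturbation series of $Q_t^{(\gamma)}\1$ is then at most $2^{-n}$ in absolute value. Hence $Q_t^{(\gamma)}\1\le C\e^{Ct}$ for all $t\ge0$. For $|\gamma|\le2$, log-convexity yields
\begin{equation}\label{L2}
\int k_t^{(\gamma)}(x,y)^2m(y)\dd y\le\sup_yk_t^{(0)}(x,y)\cdot Q_t^{(2\gamma)}\1(x)\le\frac{C\e^{Ct}}{t^N\Pi_{\vep\vee\sqrt t}(x)^2}.
\end{equation}
By the semigroup property and the Cauchy--Schwarz inequality,
\[
k_t^{(\gamma)}(x,y)\le\frac{C\e^{Ct}t^{-N}}{\Pi_{\vep\vee\sqrt t}(x)\Pi_{\vep\vee\sqrt t}(y)}.
\]
The inequalities $k^{(1)}\le(k^{(0)}k^{(2)})^{1/2}$ and $k^{(1)}\ge(k^{(0)})^2/k^{(-1)}$ now prove \eqref{gauss}.

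\step3 For $t\ge2$, Step 2 gives $k_t(x,y)\le C\e^{Ct-c|x-y|^2/t}$. Also, \eqref{L2} at time one and $\|Q_{t-2}\|_{L_2(m)\to L_2(m)}=\e^{E_\vep(t-2)}$ give $k_t\le C\e^{(E_\vep\vee0)t}$. Integrate the second bound over $|x-y|\le C't$ and the first over the complement, with $C'$ large. This standard argument \cite{Simon} proves the last assertion.
\end{proof}

To control the drift, we need a gradient bound. For $r>0$, set
\[
\omega_r=(\rho_1\wedge r)^{-\theta}\,\widetilde\omega_r(\rho_2),\qquad\widetilde\omega_r(v)=r^{\theta-1}+v^{\theta-1}\ell(v)^{-2}.
\]

\begin{prop}\label{prop:grad}
For $0<t\le T$, $|\nabla_xk_t(x,y)|\le C\omega_{\sqrt t}(x)\Gamma_t(x,y)/\Pi_{\vep\vee\sqrt t}(y)^2$.
\end{prop}
\begin{proof}
Fix $y$, and let $r=r_0\wedge\sqrt{t/2}$, where $r_0\le1$ is a constant to be chosen. Put $v_s=k_{t-r^2+s}(\cdot,y)$ for $0\le s\le r^2$, and $A=t^{-N}\Pi_{\vep\vee\sqrt t}(y)^{-2}$. By \eqref{gauss} and \eqref{shift}, there is $C_1$ such that, for every $\eta>0$,
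\[
|v_s|\le CA\,\mathsf g_s,\qquad\mathsf g_s(x)=\exp\Big\{-\frac{|x-y|^2}{8(s+C_1t)}\Big\}+\eta.
\]
These weights satisfy $\e^{-|x-z|^2/8\tau}\mathsf g_{s-\tau}(z)\le\mathsf g_s(x)$. Define
\[
J=\sup_{0<s\le r^2}\ \sup_{x\notin\Sigma}\frac{\sqrt s\,|\nabla v_s(x)|}{r\omega_r(x)\mathsf g_s(x)}.
\]
It is finite, because $r\omega_r\ge1$, $\mathsf g_s\ge\eta$, and $\nabla v_s$ is bounded for fixed $\vep$.

Write $\varrho=\rho_1\wedge r$. By \eqref{bW}, $|\bb|\le C/[\ell(r)\varrho]$ and $|W|\le C\omega_r/\varrho$. Therefore
\[
|\bb\cdot\nabla v_s+Wv_s|\le C\Big(\frac J{\ell(r)}+A\Big)\frac r{\sqrt s}\,\varrho^{-1-\theta}\widetilde\omega_r(\rho_2)\,\mathsf g_s.
\]
Insert this in Duhamel's formula
\[
\nabla v_s=\nabla P_sv_0+\int_0^s\nabla P_\tau(\bb\cdot\nabla v_{s-\tau}+Wv_{s-\tau})\dd\tau.
\]
The kernel of $\nabla P_\tau$ is bounded by $C\tau^{-N-1/2}\e^{-|x-z|^2/4\tau}$. We use half of this exponent for the weights $\mathsf g$ and the other half in Lemma~\ref{lem:avg}, and obtain
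\[
\frac{|\nabla v_s|}{\mathsf g_s}\le\frac{CA}{\sqrt s}+C\Big(\frac J{\ell(r)}+A\Big)r\,\widetilde\omega_r(\rho_2)\int_0^s\frac{(\varrho\vee\sqrt\tau)^{-1-\theta}}{\sqrt{\tau(s-\tau)}}\dd\tau.
\]
Splitting at $s/2$ shows that the integral is at most $Cs^{-1/2}\varrho^{-\theta}$. Hence $J\le CA+CJ/\ell(r)$, and $J\le CA$ if $r_0$ is small. Take $s=r^2$, let $\eta\to0$, and note that $r\asymp\sqrt t$.
\end{proof}

\subsection{Comparison of two approximations}
Consider a second admissible triple $(\phi',\lambda',\vep')$ with $\vep'\le\vep$, and mark its objects by primes. Put $\sd=|\log(a_\vep/a'_{\vep'})|$. Lemma~\ref{lem:h} (2$\cc$) and the triangle inequality give
\begin{align}
|\bb-\bb'|+\rho_2\ell(\rho_2)|W-W'|&\le C\,\frac{D(\rho_1)+\sd}{\rho_1\ell(\rho_1)},\label{diff1}\\
\frac{|\Psi-\Psi'|}{\Pi_0}+\frac{|m-m'|}{\Pi_0^2}&\le C\Big(\frac{(\vep/\rho_1)^\kappa}{\ell(\rho_1)}+\sd\Big).\label{diff2}
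\end{align}
The error will be measured by $\fe(x)=\min\{1/L,(\vep/\rho_1(x))^\kappa\}$.

\begin{prop}\label{prop:compare}
For $\vep^2\le t\le T$ and all $x,y$,
\[
|k_t(x,y)-k'_t(x,y)|\le C\big(\fe(x)+\fe(y)+\sd\big)\tG_t(x,y).
\]
\end{prop}
\begin{proof}
The two generators in \eqref{conj} have bounded coefficients and the same domain. Duhamel's formula gives
\begin{equation}\label{duhamel}
\begin{split}
&Q_{t/2}[k'_{t/2}(\cdot,y)](x)-k'_t(x,y)=I(x,y),\\
&I(x,y)=\int_0^{t/2}Q_s\Big[\big((\bb-\bb')\cdot\nabla+W-W'\big)k'_{t-s}(\cdot,y)\Big](x)\dd s.
\end{split}
\end{equation}
By continuity, this holds for every $x$. Let $I'$ be the same expression with the two triples exchanged. The symmetry of the kernels yields
\begin{equation}\label{three}
k_t(x,y)-k'_t(x,y)=I(x,y)-I'(y,x)-\int k_{t/2}(x,z)k'_{t/2}(z,y)(m-m')(z)\dd z.
\end{equation}

We estimate $I$ by \eqref{diff1}, Propositions~\ref{prop:gauss} and~\ref{prop:grad}, and \eqref{shift}. Lemma~\ref{lem:avg} applies, because the order in $\rho_1$ is at most $1+\kappa+\theta<2$ and the order in $\rho_2$ is at most one. With $r_s=\rho_1(x)\vee\sqrt s$, we get
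\[
|I(x,y)|\le C\tG_t(x,y)\int_0^{t/2}\frac{D(r_s)+\sd}{r_s\ell(r_s)}\bigg[\Big(\frac st\Big)^{(1-\theta)/2}+\frac1{\ell(\sqrt s)}\bigg]\frac{\dd s}{\sqrt s}.
\]
Replacing $r_s$ by $\sqrt s$ and using \eqref{D}, we see that the part of the integral containing $\sd$ is at most $C\sd$, and the part containing $D$ is at most $C/L$. The latter part is also at most
\[
C\vep^\kappa\int_0^\infty r_s^{-1-\kappa}s^{-1/2}\dd s=C(\vep/\rho_1(x))^\kappa.
\]
Thus $|I(x,y)|\le C(\fe(x)+\sd)\tG_t(x,y)$. The same proof bounds $I'(y,x)$, with $\fe(y)$ in place of $\fe(x)$.

By \eqref{gauss}, \eqref{diff2} and Lemma~\ref{lem:avg}, the last term of \eqref{three} is at most $C[(\vep/r_t)^\kappa/\ell(r_t)+\sd]\tG_t(x,y)$. Since $r_t\ge\vep$, \eqref{D} shows that $(\vep/r_t)^\kappa/\ell(r_t)\le C\fe(x)$.
\end{proof}

\subsection{Convergence of the kernels and the semigroups}
Given $a>0$, take any admissible triples with $\vep'\to0$ and $a'_{\vep'}\to a$. They exist by \eqref{betaeps}. By Proposition~\ref{prop:compare}, $k'_t(x,y)$ converges to a jointly continuous function $k^a_t(x,y)$ that does not depend on the chosen triples. The limit is locally Lipschitz in $\log a$, and $k^a_t\asymp\tG_t$ for $t\le T$.

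For $\|f\|_\infty\le1$, set
\[
U_t=\frac{P_{\vep;t}f}\Psi=\int k_t(\cdot,y)\Psi(y)f(y)\dd y,\qquad U^a_t=\int k^a_t(\cdot,y)\Psi^a(y)f(y)\dd y.
\]
By dominated convergence, $U^a_t(x)$ is continuous in $(a,t,x)$ for $t>0$. By Lemma~\ref{lem:avg}, it is bounded for $t\le T$. Let $\vep'\to0$ in Proposition~\ref{prop:compare} and in \eqref{diff2}, and integrate by Lemma~\ref{lem:avg}. With $\sd=|\log(a_\vep/a)|$, this gives, for $\vep^2\le t\le T$,
\begin{equation}\label{limit}
|k_t-k^a_t|(x,y)\le C\big(\fe(x)+\fe(y)+\sd\big)\tG_t(x,y),\qquad|U_t-U^a_t|\le C(\fe+\sd).
\end{equation}

Now let $a=2\e^{-\EM}\beta^{-1/2}$. Then $\sd\le C/L$ by \eqref{betaeps}, and $P_{\vep;t}f(x)\to\Psi^a(x)U_t^a(x)$ for $x\notin\Sigma$. This limit depends on $(\phi,\lambda)$ only through $\beta$, so it is the semigroup $P^\beta_tf$ of \cite{GQT,Chen24}. The function $\chi^a=\Psi^a/\Pi_0$ is continuous on $\R^{2N}$, and $\chi^a\asymp1$. We define
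\[
\fp^\beta_t(x,y)=\chi^a(x)\chi^a(y)k^a_t(x,y),\qquad\fP^\beta_tf=\chi^aU^a_t.
\]

\begin{thm}\label{thm:kernel}
{\rm(1$\cc$)} The kernel of $P^\beta_t$ is $\Pi_0(x)\Pi_0(y)\fp^\beta_t(x,y)$. The function $\fp^\beta_t$ is continuous on $\R^{2N}\times\R^{2N}$, and $\fp^\beta_t\asymp\tG_t$ for $0<t\le T$.

\noindent{\rm(2$\cc$)} For $\vep^2\le t\le T$ and all $x,y$,
\[
\bigg|\frac{P_{\vep;t}(x,y)}{\Pi_\vep(x)\Pi_\vep(y)}-\fp^\beta_t(x,y)\bigg|\le\frac CL\,\tG_t(x,y).
\]

\noindent{\rm(3$\cc$)} For $\vep^2\le t\le T$ and $x\notin\Sigma$,
\[
|P_{\vep;t}f(x)-P^{\beta_\vep}_tf(x)|\le C\|f\|_\infty\Pi_0(x)\big(\vep/\rho_1(x)\big)^\kappa.
\]
\end{thm}
\begin{proof}
Part (1$\cc$) has just been shown. By Lemma~\ref{lem:h} (3$\cc$),
\begin{equation}\label{chi}
\|\Psi/\Pi_\vep-\chi^a\|_\infty\le C/L,
\end{equation}
so (2$\cc$) follows from \eqref{limit}. For (3$\cc$), use \eqref{limit} with $a=a_\vep$, together with the bound $|\Psi-\Psi^{a_\vep}|\le C\Pi_0(\vep/\rho_1)^\kappa$ from Lemma~\ref{lem:h} (2$\cc$).
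\end{proof}

Part (3$\cc$) expands $P_{\vep;t}f(x)$ to all orders in $1/L$, since $\log\beta_\vep$ is a power series in $1/L$ and $P^\beta_tf(x)$ is entire in $\log\beta$, as we show next.

\begin{proof}[Proof of Theorem~\ref{thm:main} {\rm(1$\cc$)} and {\rm(2$\cc$)}]
We may assume $\|f\|_\infty\le1$.

\step1 We first treat $t\le T$. For $t\ge\vep^2$, \eqref{main:rate} follows from \eqref{limit} and \eqref{chi}. For $t\le\vep^2$, the bound $|\mathbf V|\le C\vep^{-2}/L$ gives $|P_{\vep;t}f-P_tf|\le C/L$. If $t>0$, apply both facts with $\sqrt t$ in place of $\vep$. This yields $|\fP^\beta_tf-P_tf/\Pi_{\sqrt t}|\le C/L$, which is trivially true for $t=0$ as well. Finally, $0\le1/\Pi_\vep-1/\Pi_{\sqrt t}\le1/L$, because the two terms agree when $\rho_1\ge\vep$, and $\Pi_\vep\ge L$ otherwise.

\step2 Continuity, boundedness and positivity in (1$\cc$) follow from Theorem~\ref{thm:kernel} (1$\cc$). For analyticity, we may take $\phi\ge0$ and $f\ge0$. The constant $\Lambda_\vep$ is affine in $\lambda$. So, by \eqref{def:P}, $\lambda\mapsto P_{\vep;t}f(x)/\Pi_\vep(x)$ is entire, its modulus is at most its value at $\mathrm{Re}\,\lambda$, and all its derivatives are nonnegative on $\R$. By Step 1 and Vitali's theorem, these properties pass to $\fP^\beta_tf(x)$ as a function of $\log\beta=2\lambda+\mathrm{const}$.

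\step3 We have $0\le\Pi_0-\Pi_\vep\le\Pi_0\ell(\rho_1)/L$. Hence Theorem~\ref{thm:kernel} bounds the kernel of $P_{\vep;1}-P_1^\beta$ by $CL^{-1}\Gamma_1(x,y)\rho_1(x)^{-1/2}\rho_1(y)^{-1/2}$. By Schur's test with the function $\rho_1^{-1/2}$ and Lemma~\ref{lem:avg}, its norm on $L_2$ is at most $C/L$. Therefore, uniformly over admissible triples,
\begin{equation}\label{Econv}
E_\vep=\beta\EN+O(1/L)=\beta_\vep\EN+O(1/L).
\end{equation}

Let $\mathcal T_\vep=\Pi_\vep^{-1}P_{\vep;1}\Pi_\vep$, and let $\mathcal T_0$ have the kernel $\fp_1^\beta(x,y)\Pi_0(y)^2$. As operators on $\mathscr B_b(\R^{2N})$, they satisfy $\|\mathcal T_\vep-\mathcal T_0\|\le C/L$ for the same reasons. Fix $q'\in(\beta\EN,q)$. By Proposition~\ref{prop:gauss} and \eqref{Econv}, $\|\mathcal T_\vep^n\|\le C\e^{q'n}$ for all small $\vep$, and hence also for $\vep=0$. Telescoping gives $\|\mathcal T_\vep^n-\mathcal T_0^n\|\le Cn\e^{q'n}/L$. With $n=\lfloor t\rfloor$, we have
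\[
P_{\vep;t}f/\Pi_\vep=\mathcal T_\vep^n\big(P_{\vep;t-n}f/\Pi_\vep\big),
\]
and $\fP_t^\beta f=\mathcal T_0^n\fP^\beta_{t-n}f$ in the limit. Step 1 now gives \eqref{main:rate} for all $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mom}]
The Feynman--Kac formula for moments \cite{BC,GQT} gives $\E[Z_\vep(t,z)^N]=P_{\vep;t}\1(0)$, and $\Pi_\vep(0)=L^{\binom N2}$. The second expectation is the average of $\Pi_0(rx)\fP_t^\beta\1(rx)$ over $|x^1|,\dots,|x^N|\le1$. By \eqref{ell}, $\Pi_0(rx)/\ell(r)^{\binom N2}$ is dominated by $\prod_\bi(1+\log^+|x^\bi|^{-1})$, and it tends to one almost everywhere. The continuity of $\fP_t^\beta\1$ finishes the proof.
\end{proof}

\subsection{The first-order term}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Fix $t>0$, $x$ and $\|f\|_\infty\le1$, and allow constants to depend on $t$. Keep $a=2\e^{-\EM}\beta^{-1/2}$.

\step1 We claim that
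\begin{equation}\label{reduce}
U_t(x)-U_t^{a_\vep}(x)=-\int_0^{\vep^2}Q_s\big[W^{a_\vep}U^{a_\vep}_{t-s}\big](x)\dd s+O(L^{-2}).
\end{equation}
Take a second triple as in Proposition~\ref{prop:compare}. Integrating \eqref{duhamel} against $\Psi'(y)f(y)\dd y$ gives
\[
U_t-U'_t=Q_{t/2}(U_{t/2}-U'_{t/2})+\int_0^{t/2}Q_s\big[(\bb-\bb')\cdot\nabla U'_{t-s}+(W-W')U'_{t-s}\big]\dd s.
\]
As in \eqref{limit}, $|U_{t/2}-U'_{t/2}|\le C(\fe+\sd)$. So the first term is $O(\vep^\kappa+\sd)$ by Lemma~\ref{lem:avg}.

For $s\le t/2$, Propositions~\ref{prop:gauss} and~\ref{prop:grad} give $|U'_{t-s}|\le C$ and $|\nabla U'_{t-s}|\le C\rho_1^{-\theta}\rho_2^{\theta-1}\ell(\rho_2)^{-2}$. By \eqref{diff1} and Lemma~\ref{lem:avg},
\[
Q_s\big[|\bb-\bb'||\nabla U'_{t-s}|\big]\le C\frac{D(\sqrt s)+\sd}{s\ell(\sqrt s)^3},\qquad Q_s|W-W'|\le C\frac{D(\sqrt s)+\sd}{s\ell(\sqrt s)^2}.
\]
The integral of the first bound over $(0,t/2)$ and that of the second over $(\vep^2,t/2)$ are $O(L^{-2}+\sd)$. By \eqref{bW}, also $\int_0^{\vep^2}Q_s|W|\dd s=O(L^{-2})$. Only $-\int_0^{\vep^2}Q_s[W'U'_{t-s}]\dd s$ remains. Let $\vep'\to0$ and $a'_{\vep'}\to a_\vep$. Dominated convergence, justified by \eqref{bW}, proves \eqref{reduce}.

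\step2 We evaluate the integrand in \eqref{reduce}. Let $s\le\vep^2$, and write $B_s=x+\sqrt s\,\xi$ with $\xi$ standard Gaussian. Then $Q_sG(x)=\E[\mathcal R\,G(x+\sqrt s\xi)]$, where
\[
\mathcal R=\exp\Big\{\int_0^s\mathbf V(B_\tau)\dd\tau\Big\}\frac{\Psi(B_s)}{\Psi(x)},\qquad|\log\mathcal R|\le\frac{C(1+|\xi|)}L
\]
by \eqref{bW}. As $\vep\to0$, uniformly in $s\le\vep^2$ and for almost every $\xi$,
\[
\sqrt s\,\ell(\sqrt s)\,b^{a_\vep}(x^\bi+\sqrt s\xi^\bi)\to-\1_{\{x^\bi=0\}}\frac{\xi^\bi}{|\xi^\bi|^2},\qquad U^{a_\vep}_{t-s}(x+\sqrt s\xi)\to U^a_t(x).
\]
By Lemma~\ref{lem:avg}, $s\ell(\sqrt s)^2W^{a_\vep}(x+\sqrt s\xi)$ is bounded in $L_{3/2}$, so we may take the limit under the expectation. In \eqref{def:W}, each coinciding triple contributes three terms, and no other term survives. By Newton's theorem and Frullani's integral, each of these terms has the limiting mean
\[
\E\bigg[\frac{\xi^1-\xi^2}{|\xi^1-\xi^2|^2}\cdot\frac{\xi^1-\xi^3}{|\xi^1-\xi^3|^2}\bigg]=\E\bigg[\frac{(1-\e^{-|\xi^1|^2/2})^2}{|\xi^1|^2}\bigg]=\int_0^\infty\frac{(1-\e^{-v})^2\e^{-v}}{2v}\dd v=\frac12\log\frac43.
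\]
With the equality in \eqref{D}, we conclude that
\[
U_t(x)=U_t^{a_\vep}(x)-\frac{3\log\frac43\cdot n_3(x)U^a_t(x)+o(1)}L.
\]

\step3 For fixed $x$, Lemma~\ref{lem:h} (2$\cc$) gives
\[
\Psi(x)/\Pi_\vep(x)=(u(0)/L)^{n_2(x)}\chi^{a_\vep}(x)\big(1+O(\vep^\kappa)\big).
\]
Multiply this by the result of Step 2, and recall that $\chi^{a_\vep}U^{a_\vep}_t=\fP_t^{\beta_\vep}f$. Then \eqref{main:first} follows from \eqref{betaeps} and (1$\cc$).
\end{proof}

\begin{rmk}[Optimality]\label{rmk:opt}
Take $f=\1$ and $x\notin\Sigma$. All derivatives of $\fP_t^\beta\1(x)$ in $\log\beta$ are nonnegative, so the first is strictly positive unless the function is constant. It is not constant. Indeed, $P^\beta_t\1(x)$ dominates the corresponding two-particle quantity, which is unbounded in $\beta$ by the explicit formula in \cite[Section~2]{Chen21}. Hence \eqref{main:first} is nonzero off $\Sigma$ if $\mathsf v\ne\lambda^2$. If $\mathsf v=\lambda^2$ and $N\ge3$, it cannot vanish both where $(n_2,n_3)=(1,0)$ and where $(n_2,n_3)=(3,1)$.

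Next, $\mathcal T_0$ is symmetric on $L_2(\Pi_0^2\dd x)$, so $\|\mathcal T_0^n\1\|_\infty\ge\e^{\beta\EN n}$. Since $\fP_1^\beta\1\asymp1$, the exponential growth rate of $\|\fP^\beta_n\1\|_\infty$ is exactly $\beta\EN$. By convexity, $\beta\partial_\beta\fP_n^\beta\1\ge\fP_n^\beta\1-\fP_n^{\beta/\e}\1$. So, if $\mathsf v\ne\lambda^2$, \eqref{main:first} shows that \eqref{main:rate} fails for every $q<\beta\EN$.
\end{rmk}

\section{Application to the growth rate for many particles}\label{sec:energy}
We turn to Theorem~\ref{thm:energy}. In this section, $C$ and $c$ are absolute constants. Since $1\le\EN<\infty$, we may assume that $N$ is large.

\subsection{An explicit approximation}
The uniformity in \eqref{Econv} lets us choose a convenient potential. Fix a smooth radial probability density $\zeta$ supported in $\{|z|\le1/2\}$. Put $\sigma=\zeta*\zeta$ and $\sigma_r=r^{-2}\sigma(\cdot/r)$. By Newton's theorem,
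\[
G_r(z):=-\int\log|z-y|\,\sigma_r(y)\dd y=-\int\log(|z|\vee r|y|)\,\sigma(y)\dd y.
\]
For $a>1$ and $0<\vep\le1$, we take
\begin{equation}\label{special}
V=\frac{2\pi\sigma_\vep}{\log a+G_\vep},\qquad H=-\frac12\Delta-\sum_\bi V(x^\bi).
\end{equation}
This potential corresponds to $g\phi=\sigma/(\log a+L+G_1)$, where $g=\Lambda_\vep/2\pi$ is fixed by $\int\phi=1$. For fixed $a$, we have $g^{-1}=L+O(1)$, so these triples are admissible for small $\vep$ and a suitable $M$. The function $v=g(\log a+L+G_1)$ satisfies $\phi v=\sigma$ and $v=1+g\mathcal G_0v$. Hence $a_\vep=a$ in Lemma~\ref{lem:scatter}, and \eqref{Econv} yields
\begin{equation}\label{Elim}
\lim_{\vep\to0}E_\vep=4\e^{-2\EM}a^{-2}\EN,\qquad E_\vep=-\inf\operatorname{spec}H.
\end{equation}
Note that a change of the unit of length to $r$ turns the parameters $(a,\vep)$ in \eqref{special} into $(a/r,\vep/r)$.

For $r\in[\vep,1]$ and $\alpha>0$, we now use the pair factor $h=1+(G_\vep-G_r)/\alpha$. We define $b$, $w=\Delta h/h+V$, $\Psi$, $m$ and $W$ from it as before. Then
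\begin{equation}\label{newh}
1\le h\le1+\frac1\alpha\log^+\frac r{|z|},\qquad|b|\le\frac{\1_{\{|z|\le r\}}}{\alpha|z|},\qquad w=V-\frac{2\pi(\sigma_\vep-\sigma_r)}{\alpha h}.
\end{equation}
By \eqref{conj}, for real $\psi=\Psi f\in H^1(\R^{2N})$,
\begin{equation}\label{form}
\langle\psi,H\psi\rangle=\int\Big(\frac12|\nabla f|^2-\sum_\bi w(x^\bi)f^2-W_3f^2\Big)m,
\end{equation}
where $W_3$ is the second sum in \eqref{def:W}.

\subsection{The lower bound}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:energy}]
By Weinstein \cite{Weinstein}, there is a smooth bounded $\mathsf u\in H^1(\R^2)$ with $\|\mathsf u\|_2=1$ and $\|\mathsf u\|_4^4=\GN\|\nabla\mathsf u\|_2^2$. Gaussians give the ratio $1/2\pi$ and do not solve the Euler--Lagrange equation, so $2\pi\GN>1$. For a large constant $K$, choose
\[
r=1/N,\qquad\alpha=2\pi\GN N-K,\qquad\log a=\alpha-G_r(0),\qquad f=\mathsf u^{\otimes N}.
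\]
Then $2N/\alpha\le2-c$ for large $N$. Since $G_r\le G_r(0)$, we have $\alpha h\ge\log a+G_\vep$, and so $w\ge2\pi\sigma_r/(\alpha h)$.

For any $n\le N$ points $x^j$, the inequality of arithmetic and geometric means and \eqref{newh} give
\[
\int\mathsf u(z)^2\prod_{j=1}^nh(z-x^j)^2\dd z\le1+\|\mathsf u\|_\infty^2\int(h^{2N}-1)\le1+Cr^2.
\]
Integrating out any set of particles, one at a time, thus costs a factor of at most $1+C/N$. This yields the first three of the following estimates, and the fourth uses $m\ge h(x^\bi)$:
\begin{gather*}
\int f^2m\le2,\qquad\int|\nabla f|^2m\le N\|\nabla\mathsf u\|_2^2+C,\qquad\int|W_3|f^2m\le\frac{CN^3r^2}{\alpha^2}\le C,\\
\int w(x^\bi)f^2m\ge\frac{2\pi}\alpha\int\mathsf u^2(\sigma_r*\mathsf u^2)\ge\frac{2\pi}\alpha\big(\|\mathsf u\|_4^4-Cr\big).
\end{gather*}
By \eqref{form},
\[
-\langle\psi,H\psi\rangle\ge\frac N2\|\nabla\mathsf u\|_2^2\Big(\frac{2\pi\GN N}\alpha-1\Big)-C\ge cK-C.
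\]
For large $K$, we get $E_\vep\ge1$ for all $\vep\le r$. By \eqref{Elim} and $G_r(0)=\log N+G_1(0)$, it follows that $\EN\ge ca^2\ge cN^{-2}\e^{4\pi\GN N}$.
\end{proof}

\subsection{Stability at one scale}
Set
\[
S(x)=\sum_{i,j=1}^N\sigma(x^i-x^j)=\Big\|\sum_j\zeta(\cdot-x^j)\Big\|_2^2.
\]
The next proposition treats states with no large cluster below the unit scale. Its proof combines a three-particle Hardy inequality, in the spirit of \cite{HHLT}, with a version of L\'evy-Leblond's reduction to one-body operators \cite{LL,Lewin}.

\begin{prop}\label{prop:local}
There are absolute constants $K,\eta_0,C>0$ with the following property. Let $1/N\le\eta\le\eta_0$, $n=\lceil\eta N\rceil$, and $\log a\ge2\pi\GN N(1+K\eta)$. Let $\psi$ be Lipschitz with compact support. Suppose either that $\vep=1$, or that $\psi(x)=0$ whenever a closed disc of radius $1/2$ contains $n$ of the points $x^j$. Then
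\[
\langle\psi,H\psi\rangle\ge\int\Big(\frac\eta NS-C\Big)\psi^2.
\]
\end{prop}
\begin{proof}
Take $r=1$ and $\alpha=\log a\ge N$ in \eqref{newh}, and write $\psi=\Psi f$. On the unit disc, $G_1\ge0$, so $\alpha h\le\log a+G_\vep$. Hence $w\le2\pi\sigma/\alpha$. If $\vep=1$, then $m=1$ and $W_3=0$, so the estimates \eqref{W3} and \eqref{mi} below are trivial. We prove them under the other hypothesis. The constants $C$ do not depend on $K$.

\step1 We bound $W_3$. Let $\nu(z)=(1+|z|)^{-3}$, $\nu_{ij}=\nu(x^i-x^j)$, $r_{ij}=|x^i-x^j|$, and
\[
Y=\sum_{i,j,k\text{ distinct}}\frac{\nu_{ij}\nu_{ik}}{r_{ij}r_{ik}}.
\]
Then $|W_3|\le CN^{-2}Y$. Where $f\ne0$, we have $\sum_j\nu_{ij}\le Cn$ for every $i$. Also, $\nu\le C\,\zeta*\nu*\zeta$ and Young's inequality give $\sum_{i,j}\nu_{ij}\le CS$.

Fix distinct $i,j,k$, and put $\varrho=r_{ij}+r_{ik}$. In the variables $(x^j,x^k)$, the vector field
\[
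X=\frac1\varrho\Big(\frac{x^j-x^i}{r_{ij}},\frac{x^k-x^i}{r_{ik}}\Big)\quad\text{satisfies}\quad\operatorname{div}X=\frac1{r_{ij}r_{ik}}-\frac2{\varrho^2}\ge\frac1{2r_{ij}r_{ik}},
\]
since $\varrho^2\ge4r_{ij}r_{ik}$. Integrate by parts against $\nu_{ij}\nu_{ik}f^2m$, and use $|\nabla\nu|\le3\nu$. By the elementary inequality $2st\le s^2/4+4t^2$, the multiples of $f^2/\varrho^2$ that arise can be absorbed on the left. We obtain
\[
\int\frac{\nu_{ij}\nu_{ik}}{r_{ij}r_{ik}}f^2m\le C\int\nu_{ij}\nu_{ik}\bigg(|\nabla_jf|^2+|\nabla_kf|^2+f^2+\frac{|\nabla_j\log m|+|\nabla_k\log m|}\varrho f^2\bigg)m.
\]
By \eqref{newh}, $|\nabla_j\log m|\le CN^{-1}\sum_{l\ne j}\nu_{jl}/r_{jl}$. Now sum over $i,j,k$. For the terms with $l\ne i$, use $\varrho\ge r_{ij}$ and sum $\nu_{ik}$ over $k$; their total is at most $C(n/N)Y$. For $l=i$, use $\varrho\ge r_{ik}$; the total is at most $CY/N$. The term with $\nabla_k\log m$ is symmetric. For small $\eta_0$, all of these are absorbed on the left, so
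\[
\int Yf^2m\le Cn^2\int|\nabla f|^2m+Cn\int Sf^2m.
\]
Consequently,
\begin{equation}\label{W3}
\int|W_3|f^2m\le C\eta\int\Big(|\nabla f|^2+\frac SNf^2\Big)m.
\end{equation}
With $\gamma=2\pi N/\alpha+C\eta$, \eqref{form} now gives
\begin{equation}\label{meanfield}
\langle\psi,H\psi\rangle-\frac\eta N\int S\psi^2\ge\int\Big(\frac{1-C\eta}2|\nabla f|^2-\frac\gamma{2N}Sf^2\Big)m.
\end{equation}

\step2 We linearize $S$. Let $\mu_i=N^{-1}\sum_{j\ne i}\zeta(\cdot-x^j)$, which does not depend on $x^i$. We have $S=N\sum_i(\zeta*\mu_i)(x^i)+N\sigma(0)$ and $S\ge N^2\|\mu_i\|_2^2$. Writing $S=2S-S$, we get
\begin{equation}\label{linear}
\frac S{2N}\le\sum_i\Big[(\zeta*\mu_i)(x^i)-\frac12\|\mu_i\|_2^2\Big]+\sigma(0).
\end{equation}

Fix $i$ and the other particles, and regard $f$ as a function on $\R^2$, which we may assume is not identically zero. Up to a constant factor, $m$ is then $m_i=\prod_{j\ne i}h(\pm(\cdot-x^j))^2\ge1$. We claim that
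\begin{equation}\label{mi}
\|\zeta*(m_i-1)^2\|_\infty\le C\eta^2.
\end{equation}
On a disc of radius $1/2$, at most $Cn$ factors of $m_i$ differ from one. There, \eqref{newh} gives $\log m_i\le C\eta\overline G$, where $\overline G$ is an average of translates of $\log^+|z|^{-1}$. For small $\eta_0$, this implies $(m_i-1)^2\le C\eta^2\e^{\overline G}$. By convexity, the integral of $\e^{\overline G}$ over the disc is at most $C$, and \eqref{mi} follows.

Since $(\zeta*\mu_i)^2\le\zeta*\mu_i^2$, \eqref{mi} implies $\|(\zeta*\mu_i)m_i\|_2\le(1+C\eta)\|\mu_i\|_2$. By the Gagliardo--Nirenberg inequality and $m_i\ge1$,
\begin{align*}
\int_{\R^2}(\zeta*\mu_i)f^2m_i&\le(1+C\eta)\|\mu_i\|_2\,\GN^{1/2}\|f\|_2\|\nabla_if\|_2\\
&\le\frac12\|\mu_i\|_2^2\int_{\R^2}f^2m_i+\frac{(1+C\eta)^2\GN}2\int_{\R^2}|\nabla_if|^2m_i.
\end{align*}
Integrate over the other particles, sum over $i$, and use \eqref{linear}:
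\[
\int\frac S{2N}f^2m\le\frac{(1+C\eta)^2\GN}2\int|\nabla f|^2m+\sigma(0)\int\psi^2.
\]
Finally, $\gamma\GN\le(1+K\eta)^{-1}+C\eta$. Choose $K$ large and then $\eta_0$ small, so that $\gamma\GN(1+C\eta)^2\le1-C\eta$. The proposition follows from \eqref{meanfield}.
\end{proof}

\subsection{Localization in scale}

\begin{proof}[End of the proof of Theorem~\ref{thm:energy}]
Take $\eta=K'N^{-1/3}$ for a large constant $K'$, $n=\lceil\eta N\rceil$, $\log a=2\pi\GN N(1+K\eta)$, and $\vep=2^{-k_0}$ with $k_0\ge1$. We measure the size of the tightest cluster of $n$ particles by
\[
R(x)=\min_{A\subset\{1,\dots,N\},\,|A|=n}\ \min_{z\in\R^2}\Big(\frac1n\sum_{j\in A}|x^j-z|^2\Big)^{1/2}.
\]
This is the minimum of the distance-to-measure function of \cite{CCM}. It has three properties:
\begin{enumerate}
\item[(i)] $R$ is Lipschitz with constant $n^{-1/2}$.
\item[(ii)] If $R(x)>r/2$, then no closed disc of radius $r/2$ contains $n$ of the points $x^j$.
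\item[(iii)] If $R(x)<2r$, then some disc of radius $4r$ contains at least $3n/4$ of them. By the Cauchy--Schwarz inequality, $S(x/r)\ge cn^2$.
\end{enumerate}

Let $\overline R=(R\vee\vep)\wedge1$ and $r_k=2^{-k}$. For $0\le k\le k_0$, define
\[
\chi_k=\cos\Big(\frac\pi2\log_2\frac{\overline R}{r_k}\Big)\1_{\{r_k/2<\overline R<2r_k\}}.
\]
Then $\sum_k\chi_k^2=1$, and (i) gives $\sum_k|\nabla\chi_k|^2\le Cn^{-1}\sum_kr_k^{-2}\chi_k^2$. For $\psi\in C_c^\infty(\R^{2N})$, the IMS localization formula reads
\[
\langle\psi,H\psi\rangle=\sum_k\langle\chi_k\psi,H\chi_k\psi\rangle-\frac12\int\sum_k|\nabla\chi_k|^2\psi^2.
\]
We apply Proposition~\ref{prop:local} to $\chi_k\psi$ in the unit of length $r_k$, where the parameters are $a/r_k\ge a$ and $\vep/r_k\le1$. For $k<k_0$, its hypothesis holds by (ii), and for $k=k_0$, the rescaled $\vep$ equals one. Hence
\[
\langle\psi,H\psi\rangle\ge\sum_kr_k^{-2}\int\Big(\frac\eta NS(x/r_k)-C\Big)\chi_k^2\psi^2\dd x.
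\]
For $k\ge1$, (iii) applies wherever $\chi_k\ne0$. The bracket is then at least $c\eta^3N-C$, which is nonnegative for large $K'$. The term $k=0$ is at least $-C\int\psi^2$. Thus $E_\vep\le C$ for every $k_0$, and \eqref{Elim} gives
\[
\EN\le Ca^2\le C\exp\big\{4\pi\GN N+CN^{2/3}\big\}.\qedhere
\]
\end{proof}

The trial state in the lower bound is symmetric, and the upper bound holds on all of $L_2(\R^{2N})$. So the theorem applies equally to the bosonic Hamiltonian.

\section{Some Gaussian estimates}\label{sec:gauss}
We record the two tools used throughout Section~\ref{sec:weight}. The first is a known result.

\begin{thm}[\cite{FKS,Sturm}]\label{thm:cited}
Let $m$ be a continuous function on $\R^d$, bounded above and away from zero, whose average over every ball is at most $A$ times its infimum over that ball. Let $p_t(x,y)$ be the heat kernel, with respect to $m(y)\dd y$, of the Dirichlet form $\frac12\int|\nabla f|^2m$ on $H^1(\R^d)$. There is $C=C(d,A)$ such that, for all $t>0$ and all $x,y$,
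\[
C^{-1}\e^{-C|x-y|^2/t}\le p_t(x,y)\Big(\int_{\mathsf B(x,\sqrt t)}m\int_{\mathsf B(y,\sqrt t)}m\Big)^{1/2}\le C\e^{-|x-y|^2/(Ct)}.
\]
\end{thm}

The hypothesis says that $m$ is an $A_1$ weight, and hence an $A_2$ weight. So $m\dd x$ is doubling and satisfies the Poincar\'e inequality on balls \cite[Section~1]{FKS}. These two properties imply the Gaussian bounds \cite[Section~4]{Sturm}.

For the second tool, we say that $f:(0,\infty)\to(0,\infty)$ has \emph{order $\alpha$} with constant $C_0$ if
\[
C_0^{-1}\le f(r)/f(R)\le C_0(R/r)^\alpha,\qquad0<r\le R.
\]
Orders add under products. By \eqref{ell}, $r^{-\alpha}\ell(r)^{-p}$ has order $\alpha$ for $\alpha>0$ and $p\ge0$. The functions $D(r)$, $(r\wedge r')^{-\alpha}$ and $\widetilde\omega_{r'}(r)$ have orders $\kappa$, $\alpha$ and $1-\theta$, with constants that do not depend on $\vep$ or $r'$.

\begin{lem}\label{lem:avg}
Let $f_1,f_2$ have order $\alpha<2$ with constant $C_0$. For $0<s\le T$ and all $x$,
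\[
\int\Gamma_s(x,z)\,\Xi_s(z)f_1(\rho_1(z))f_2(\rho_2(z))\dd z\le Cf_1\big(\rho_1(x)\vee\sqrt s\big)f_2\big(\rho_2(x)\vee\sqrt s\big),
\]
where $C$ depends only on $N,T,\alpha,C_0$ and the constant $c$ in $\Gamma_s$. Since $\Xi_s\ge1$, the bound also holds without $\Xi_s$.
\end{lem}
\begin{proof}
Put $r=\sqrt s$ and fix $\alpha'\in(\alpha,2)$. The functions $\rho_1,\rho_2$ are $2$-Lipschitz. Hence, for $n=1,2$,
\[
f_n(\rho_n(z))\le C\Big(1\vee\frac r{\rho_n(z)}\Big)^\alpha\Big(1+\frac{|x-z|}r\Big)^\alpha f_n\big(\rho_n(x)\vee r\big).
\]
By \eqref{ell}, $\Xi_s\le C(1\vee r/\rho_1)^{\alpha'-\alpha}$. The powers of $1+|x-z|/r$ are absorbed by halving $c$. It remains to bound, for pairs $\bi\ne\bj$,
\[
\int\Gamma_s(x,z)\Big(1\vee\frac r{|z^\bi|}\Big)^{\alpha'}\Big(1\vee\frac r{|z^\bj|}\Big)^{\alpha'}\dd z,
\]
where the last factor is omitted if $N=2$. The map $z\mapsto(z^\bi,z^\bj)$ is onto $\R^4$. So, under the Gaussian weight, $(z^\bi,z^\bj)/r$ and its two marginals have densities bounded uniformly in $x$ and $s$. Since $|y|^{-\alpha'}$ is integrable over the unit disc, the integral is bounded.
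\end{proof}

\end{document}
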